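# Shalika germs: an exact motivic formula and the optimal uniform bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the canonical Shalika germs of reductive groups are motivic functions on the whole regular semisimple set, with no denominator, uniformly over all $p$-adic fields. In large residue characteristic we find their exact order of magnitude: on $\varpi^n$ times a parahoric subalgebra, the supremum of the normalized germ of a nilpotent element $e$ is $q^{-(n+1)\delta}$ up to bounded factors, where $\delta$ is the dimension of the Springer fibre of $e$. The method also shows that normalized orbital integrals on reductive Lie algebras are bounded in every characteristic, which proves a conjecture of Aizenbud, Gourevitch, Kazhdan and Sayag.

## 1. Introduction

### 1.1. Normalizations

Let $F$ be a non-archimedean local field with integers $\mathfrak o$, maximal ideal $\mathfrak p=\varpi\mathfrak o$, and residue field $k$ of order $q$ and characteristic $p$. We take $\operatorname{vol}(\mathfrak o)=1$ and $|\varpi|=q^{-1}$, and extend $|\cdot|$ to $\bar F$.

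Let $G$ be a connected reductive $F$-group with absolute root system $\Phi$ and Weyl group $W$. Put $N=|\Phi|/2$ and write $gY=\operatorname{Ad}(g)Y$. For regular semisimple $X$ put
$$D(X)=\prod_{\alpha\in\Phi}\alpha(X),\qquad \rho(X)=\max_{\alpha\in\Phi}|\alpha(X)|.$$

Except in Theorem C and §2, the characteristic of $F$ is zero or large in terms of $\Phi$. Germs are invariant under central translations, so we work on the derived algebra $\mathfrak g$ of $\operatorname{Lie}G$, with Killing form $B$.

A $G(F)$-orbit $\Omega\subset\mathfrak g$, of dimension $2d=2d(\Omega)$, carries a symplectic form and a measure
$$\omega_Y([A,Y],[A',Y])=B(Y,[A,A']),\qquad \mu_\Omega=|\omega^d/d!|.$$
For regular semisimple $X$ with centralizer $T$, the measure $\mu_X:=\mu_{G(F)X}$ is $|D(X)|^{1/2}$ times the orbital integral for the measure on $G/T$ defined by $B$.

For a nilpotent orbit $\mathcal O$ put $\delta(\mathcal O)=N-d(\mathcal O)$. The *canonical normalized Shalika germs* [K2, §17] are the unique functions $\Gamma_{\mathcal O}$ on $\mathfrak g^{\rm rs}$ such that
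$$\mu_X(\varphi)=\sum_{\mathcal O}\Gamma_{\mathcal O}(X)\mu_{\mathcal O}(\varphi)\tag{1}$$
for each $\varphi\in C_c^\infty(\mathfrak g)$ and all sufficiently small $X$, and
$$\Gamma_{t\mathcal O}(tX)=|t|^{\delta(\mathcal O)}\Gamma_{\mathcal O}(X)\qquad(t\in F^\times).\tag{2}$$
Recall that $t^2\mathcal O=\mathcal O$.

### 1.2. Previous results

Frechette, Gordon and Robson [FGR] proved that Shalika germs of $\mathfrak{sl}_n$ and $\mathfrak{sp}_{2n}$ are motivic, with three restrictions:

- the residue characteristic is large;
- the statement holds only near $0$;
- one must divide by a motivic constant, which need not be invertible among motivic functions.

They deduced a bound $q^{a+bn}$ on families of congruence lattices, with unspecified $a,b$. Gordon and Hales [GH, Theorem 1] extended the motivic statement to all reductive groups, with the same three restrictions.

For large $p$, Tsai [Ts, §5] estimated germs inductively and bounded the normalized orbital integrals of parahoric subalgebras by $q^{O((\dim G)^2\operatorname{rk}G)}$. Kivinen and Tsai [KT] gave combinatorial formulas for the germs of tamely ramified elements of $\mathrm{GL}_n$. The estimates of Cluckers, Glazer and Hendel [CGlH] for flat maps whose fibres have rational singularities apply to the Chevalley map. For large $p$ they bound its density by an unspecified constant.

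In positive characteristic, Aizenbud, Gourevitch, Kazhdan and Sayag [AGKS] conjectured that the characteristic polynomial map on $\mathfrak{gl}_n$ pushes smooth compactly supported measures to measures of bounded density. They proved this in characteristic $>n/2$, and explained a gap in an earlier proof of the general case. With Avni they proved that the density lies in $L^t$ for all $t<\infty$ [A1], and obtained an analogue for unitary groups in odd characteristic [A2].

### 1.3. New results

We use motivic functions in the sense of [CH] and [CGH, Definition 1.2.5]. They are defined as in [FGR], but with the residue rings $\mathfrak o/n\mathfrak p$ allowed as sorts. They are evaluated on all local fields of characteristic zero or sufficiently large characteristic. For large $p$ they are the usual motivic functions.

A *definable family of reductive groups* consists of a definable set $Z$ and connected reductive groups $G_z\subset\mathrm{GL}_K$, for $z\in Z_F$, such that $G_z(F)$ and $\mathfrak g_z$ are uniformly definable. Finitely many families contain all groups with a given absolute root datum. To see this, let $z$ run over Galois extensions of bounded degree together with cocycles, as in [GH, §2.2]; this step needs no tameness.

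For an $\mathfrak{sl}_2$-triple $(e,h,f)$, possibly zero, write the centralizer $\mathfrak g_f$ as the sum of its $h$-eigenspaces $\mathfrak g_f(-j)$, $j\ge0$. Fix a matrix realization of $\mathfrak g$, and let $\operatorname{ord}$ be the least valuation of an entry. The Slodowy slice $S=e+\mathfrak g_f$ is exhausted by the compact open sets
$$S_n=\Big\{e+\sum_jZ_j:\ Z_j\in\mathfrak g_f(-j),\ \operatorname{ord}Z_j\ge-n(j+2)\Big\}.$$

**Theorem A.**

(a) *Let $e\in\mathcal O$, $\delta=\delta(\mathcal O)$ and $X\in\mathfrak g^{\rm rs}$. For large $n$, the volume*
$$v_X(n)=\int_{G(F)X\cap S_n}|\omega^\delta/\delta!|$$
*is a polynomial in $q^{2n}$ of degree at most $\delta$. Its constant term is $\Gamma_{\mathcal O}(X)$.*

(b) *For every definable family of reductive groups there is a motivic function $\mathbf\Gamma$ such that*
$$\mathbf\Gamma_F(z,e,X)=\Gamma_{G_z(F)e}(X)$$
*for all $z\in Z_F$, all nilpotent $e\in\mathfrak g_z$ and all $X\in\mathfrak g_z^{\rm rs}$. This holds for every $F$ of characteristic zero, whatever its residue characteristic, and for every $F$ of sufficiently large characteristic.*

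Part (b) removes all three restrictions above.

**Theorem B.** *There are $p_0$ and $C$, depending only on $\Phi$, such that the following hold whenever $p\ge p_0$.*

(a) *If $n\in\mathbb Z$ and $\rho(X)\le q^{-n}$, then*
$$|\Gamma_{\mathcal O}(X)|\le C\,q^{-(n+1)\delta(\mathcal O)}.$$

(b) *If $\operatorname{char}F=0$, then for all complex numbers $a_{\mathcal O}$,*
$$\max_{\mathcal O}|a_{\mathcal O}|\le C\sup_{\rho(X)<1}\Big|\sum_{\mathcal O}a_{\mathcal O}\,q^{\delta(\mathcal O)}\Gamma_{\mathcal O}(X)\Big|.$$

On a parahoric subalgebra $\mathfrak g_{x,0}$ we have $\rho\le1$, and every $X$ with $\rho(X)<1$ is conjugate into $\mathfrak g_{x,0}$. So for $p$-adic fields with $p\ge p_0$, and for **every** nilpotent orbit, Theorem B and (2) give
$$C^{-1}q^{-(n+1)\delta(\mathcal O)}\le\sup_{X\in\varpi^n\mathfrak g_{x,0}}|\Gamma_{\mathcal O}(X)|\le Cq^{-(n+1)\delta(\mathcal O)}.$$
For these lattices and measures, the optimal exponents in the bound of [FGR] are therefore $a=b=-\delta(\mathcal O)$.

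**Corollary.** *For each absolute root datum there are $C$ and an integer $c\ge1$ such that, over every $p$-adic field and for every group with that root datum,*
$$|\Gamma_{\mathcal O}(X)|\le C|c|^{-1}q^{-(n+1)\delta(\mathcal O)}\qquad\text{whenever }\rho(X)\le q^{-n}.$$

Now let $F$ have arbitrary characteristic. For a maximal torus $T$, give $(G/T)(F)$ the invariant measure $d\dot g$ dual to the wedge of the root vectors of a Chevalley system over a splitting field. For $X\in\operatorname{Lie}T$ with $D(X)\ne0$ put
$$SO_X(\varphi)=|D(X)|^{1/2}\int_{(G/T)(F)}\varphi(gX)\,d\dot g .$$

**Theorem C.** *Over any non-archimedean local field, $\sup_{T,X}|SO_X(\varphi)|<\infty$ for every $\varphi\in C_c^\infty(\operatorname{Lie}G)$. If $G$ is reductive over $\mathfrak o$ and $\varphi$ is the indicator function of $(\operatorname{Lie}G)(\mathfrak o)$, then*
$$SO_X(\varphi)\le C_0:=|W|\,(4N+2)^{2N|\operatorname{Aut}\Phi|}.$$
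*In particular, the conjecture of [AGKS] holds in every characteristic.*

**Sources of ideas.** Transverse slices and their contracting actions go back to Harish-Chandra. For regular $\mathcal O$, Theorem A(a) is Shelstad's formula in the form given by Kottwitz [K1]. In general it is close in spirit to Langlands' principal value integrals [La]. The charts in §2 come from the Grothendieck–Springer resolution and from Ranga Rao's work. The triangular test functions in §5 are those of Barbasch–Moy and DeBacker, and §6 adapts the cuspidal-function methods of Harish-Chandra and Waldspurger.

## 2. A volume estimate and the proof of Theorem C

Over a splitting field, the integral points of an orbit are covered by at most $|W|$ boxes. In each box the $F$-rational points lie on an $F$-variety of bounded degree. We bound its volume by the following standard estimate (compare [Oe]).

**Lemma 1.** *Let $V\subset\mathbb A^K_F$, with coordinates $y_1,\dots,y_K$, be defined by equations of degree at most $b\ge1$. Let $M\subset\mathfrak o^K$ be an open subset of $V(F)$ along which $V$ is smooth of dimension $n$. Then*
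$$\int_M\max_{|I|=n}|dy_I|\le(2b)^K.$$

*Proof.* Fix $I$. By change of variables, $\int_M|dy_I|$ is the integral over $c\in\mathfrak o^n$ of the number of points of $M$ with $y_I=c$ and $dy_I\neq0$. These are isolated points of $V\cap\{y_I=c\}$. By Bézout's inequality there are at most $b^K$ of them. There are at most $2^K$ sets $I$. ∎

### Charts on an orbit

Let $H$ be $G$ or a twisted Levi subgroup of $G$, and put $\mathfrak h=\operatorname{Lie}H$. Let $Y_1\in\mathfrak h$ have geometric orbit $\mathbf\Omega$ of dimension $2d$. Let $T\subset H$ be a maximal $F$-torus, and let $E/F$ be a finite Galois extension splitting its image in $G_{\rm ad}$. One can take $[E:F]\le|\operatorname{Aut}\Phi|$. We consider two cases.

- $Y_1\in\operatorname{Lie}T$ is regular semisimple in $\mathfrak h$, and $F$ is arbitrary. Let $P\supset T$ be a Borel subgroup of $H_E$ with nilradical $\mathfrak n$, and put $\mathfrak a=Y_1+\mathfrak n$.
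- $Y_1$ is nilpotent, and $\operatorname{char}F$ is zero or large. Let $P$ be its Jacobson–Morozov parabolic, with Lie algebra $\mathfrak h(\ge0)$, and put $\mathfrak a=\mathfrak h(\ge2)$.

In both cases $\mathfrak a^\circ=P\cdot Y_1$ is open in the affine space $\mathfrak a$. The variety $\widetilde\Omega=H\times^P\mathfrak a^\circ$ is $H/T$ in the first case and $\mathbf\Omega$ in the second, so it is defined over $F$. The map $\widetilde\Omega\to\mathbf\Omega$ is étale. It is an isomorphism in characteristic zero or large characteristic.

Fix $r\in\mathbb R$, a point $x$ of the building of $H_E$, and an apartment containing $x$. Moy–Prasad filtrations over $E$ are indexed by the valuation extending that of $F$. At most $|W|$ conjugates $(P',\mathfrak a')$ of $(P,\mathfrak a)$ have $P'$ containing the torus of this apartment. For each, let $U'$ be the unipotent radical opposite to $P'$, and put $U'_x=U'(E)\cap H(E)_{x,0}$.

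By the Iwasawa decomposition and the Iwahori factorization, every $E$-rational conjugate of $P$ is $uP'u^{-1}$ for some such $P'$ and some $u\in U'_x$. Hence the points of $\widetilde\Omega(E)$ lying over $\mathfrak h_{E,x,r}$ are covered by the *boxes*
$$U'_x\times(\mathfrak a'\cap\mathfrak h_{E,x,r}),$$
which map to $\mathfrak h\otimes E$ by $\pi(u,a)=ua$.

Rescaled root coordinates $z_1,\dots,z_{2d}$ identify a nonempty box with $\mathfrak o_E^{2d}$. An $\mathfrak o$-basis of $\mathfrak o_E$ then identifies it with $\mathfrak o^K$, where $K=2d[E:F]$, with coordinates $y_j$. A monomial of degree $i$ in the coordinates of $u$ changes the height of a weight by at least $i$, and heights lie in $[-N,N]$. So $\pi$ has degree at most $2N+1$.

Let $A\subset\mathfrak h$ be an affine $F$-subspace. In a given box, let $M$ be the set of points of $\widetilde\Omega(F)$ lying over a point where $\mathbf\Omega$ meets $A$ transversally. The condition $\pi(z)\in A$ consists of affine $F$-linear conditions on $\pi(z)\in\mathfrak h\otimes E$. It therefore defines a subscheme $V\subset\mathbb A_F^K$ by equations of degree at most $2N+1$.

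Weil restriction preserves étale maps, so near $M$ the scheme $V$ is étale over $\mathbf\Omega\cap A$. Thus $V$ is smooth along $M$, and $M$ is open in $V(F)$. Lemma 1 gives
$$\sum_{\rm boxes}\int_M\max_{|I|=\dim M}|dy_I|\le|W|(4N+2)^{2N[E:F]}.\tag{3}$$

### Proof of Theorem C

Suppose first that $G$ is reductive over $\mathfrak o$. Take $H=G$, $Y_1=X$, $A=\mathfrak h$ and $r=0$, and let $x$ be the given hyperspecial point. The $z_i$ can be taken to be Chevalley coordinates.

Let $X'$ be the conjugate of $X$ in $\mathfrak a'$ that lies in the Cartan subalgebra of the apartment. On the big cell $\{unX':u\in U',\ n\in R_u(P')\}$ we have $d\dot g=|du\,dn|$. The map $n\mapsto nX'$ is an isomorphism onto $\mathfrak a'$, with Jacobian of absolute value $|D(X)|^{1/2}$. Hence, on $M$,
$$|D(X)|^{1/2}d\dot g=|dz_1\wedge\dots\wedge dz_{2N}|\le\max_I|dy_I|,$$
because each $z_i$ is an $\mathfrak o_E$-linear combination of the $y_j$. Now (3) gives the bound $C_0$.

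For general $G$, fix a Galois splitting field $E_0$ and a Chevalley model over $\mathfrak o_{E_0}$. Dilating $X$ and $\varphi$ together by $t$ multiplies $SO_X(\varphi)$ by $|t|^N$. So we may assume that $\varphi$ is supported in the Lie algebra of this model. The same argument now applies with $E\supset E_0$ of degree at most $[E_0:F]\,|\operatorname{Aut}\Phi|$.

Finally, take $G=\mathrm{GL}_n$. Matrices with inseparable characteristic polynomial form a null set. The Jacobian of the characteristic polynomial map on a Cartan subalgebra has absolute value $|D|^{1/2}$. By the Weyl integration formula, the pushforward of $\varphi\,dY$ therefore has density $SO_X(\varphi)$ at the characteristic polynomial of $X$. This proves the conjecture. ∎

## 3. Slices and the proof of Theorem A(a)

Let $\Sigma$ be an open subset of an affine subspace of $\mathfrak g$ with direction $\mathfrak s$. Put $V=\mathfrak s^\perp$, so that $\mathfrak g/\mathfrak s=V^*$. For $Y\in\Sigma$ define a form on $V$ by $\beta_Y(v,v')=B(Y,[v,v'])$.

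Call $\Sigma$ a *good slice* if the forms $\beta_Y$ are nondegenerate and $|\operatorname{Pf}\beta_Y|$ is constant on $\Sigma$. In that case $v\mapsto[v,Y]$ is an isomorphism $V\to\mathfrak g/\mathfrak s$. It carries the Liouville measure of $\beta_Y$ to a measure $\kappa$ independent of $Y$. We choose Haar measures on $\mathfrak g$ and $\mathfrak s$ with quotient $\kappa$.

**Lemma 2.** *Let $\Sigma$ be a good slice. Every orbit $\Omega$ meets $\Sigma$ transversally, in a symplectic submanifold of dimension $\dim\Omega-\dim V$. Let $\nu_\Omega$ be the Liouville measure of this submanifold.*

*For $\alpha\in C_c^\infty(G(F)\times\Sigma)$, the pushforward of $\alpha\,dg\,dY$ under $(g,Y)\mapsto gY$ has a density $\varphi_\alpha\in C_c^\infty(\mathfrak g)$, and for every $\Omega$,*
$$\mu_\Omega(\varphi_\alpha)=\iint\alpha(g,Y)\,dg\,d\nu_\Omega(Y).$$

*Proof.* For $Y\in\Omega\cap\Sigma$ we have $\mathfrak g=[V,Y]\oplus\mathfrak s$. This gives transversality and
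$$T_Y\Omega=[V,Y]\oplus(T_Y\Omega\cap\mathfrak s).$$
The summands are $\omega$-orthogonal, because $\omega_Y([v,Y],Z)=B(v,Z)$. So $\Omega\cap\Sigma$ is symplectic, and the quotient density $\mu_\Omega/\nu_\Omega$ on $\mathfrak g/\mathfrak s$ is $\kappa$.

The submersions $G(F)\times\Sigma\to\mathfrak g$ and $G(F)\times(\Sigma\cap\Omega)\to\Omega$ have the same fibres over $\Omega$. At $(1,Y)$ both fibre densities equal $dg/\kappa$, so by equivariance they agree everywhere. Integration along the fibres gives the formula. ∎

**The Slodowy slice is good.** For $S=e+\mathfrak g_f$ we have $V=[f,\mathfrak g]$. Let $\lambda$ be the cocharacter attached to $h$, and put $\sigma_tY=t^2\lambda(t)^{-1}Y$. This map fixes $e$ and acts on $\mathfrak g_f(-j)$ by $t^{j+2}$.

Since $V$ is $\lambda$-stable, $\operatorname{Pf}\beta_{\sigma_tY}=t^i\operatorname{Pf}\beta_Y$ for a fixed integer $i$. The form $\beta_e$ is nondegenerate because $\mathfrak g=V\oplus\mathfrak g_e$. Taking $Y=e$ gives $i=0$. Letting $t\to0$ then shows that $\operatorname{Pf}\beta_Y$ is constant on $S$.

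If a nilpotent orbit $\mathcal O'$ meets $S$, then $d(\mathcal O')\ge d(\mathcal O)$ by Lemma 2. In case of equality, $\mathcal O'\cap S$ is discrete and $\sigma_t$-stable, so it equals $\{e\}$. Thus
$$\mathcal O\cap S=\{e\},\qquad\text{and every other nilpotent orbit meeting $S$ has larger dimension.}\tag{4}$$

**Proof of Theorem A(a).** By Lemma 2 there is a test function $\varphi$ with $\mu_\Omega(\varphi)=\nu_\Omega(S_0)$ for all $\Omega$. The map $\sigma_{\varpi^n}$ carries $S_n$ to $S_0$, carries the orbit of $X$ to that of $\varpi^{2n}X$, and multiplies $\omega$ by $\varpi^{2n}$. Therefore
$$v_X(n)=q^{2n\delta}\mu_{\varpi^{2n}X}(\varphi).$$
For large $n$, equations (1) and (2) give
$$v_X(n)=\sum_{\mathcal O'}\Gamma_{\mathcal O'}(X)\,\nu_{\mathcal O'}(S_0)\,q^{2n(d(\mathcal O')-d(\mathcal O))}.$$
By (4), this is a polynomial in $q^{2n}$ of degree at most $\delta$, with constant term $\Gamma_{\mathcal O}(X)$. ∎

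## 4. Proof of Theorem A(b)

We use two closure properties of motivic functions, both valid uniformly in the fields under consideration.

- The integral over $F^m$ of a motivic function with parameters agrees with a motivic function wherever it converges absolutely [CH].
- The pointwise limit of a motivic function, as an integer variable tends to $+\infty$, agrees with a motivic function wherever it exists [CGH, §3].

As noted in [CGH, §1.2], these statements hold for functions without additive characters.

Partition the space of triples $(z,e,X)$ definably so that $\delta$ is constant. We can complete $e$ to an $\mathfrak{sl}_2$-triple definably, as follows. Solve the linear equation $[[e,u],e]=2e$ and put $h=[e,u]$. Then solve the linear equations $[e,f]=h$ and $[h,f]=-2f$. These systems are solvable by the Jacobson–Morozov theorem and Morozov's lemma, and Gaussian elimination chooses solutions definably.

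Consequently the manifolds $M=G_z(F)X\cap S_n$, their tangent spaces $[\mathfrak g,Y]\cap\mathfrak g_f$, and their forms $\omega$ are definable in $(z,e,X,n)$.

Order the sets $I$ of $2\delta$ matrix coordinates. Let $M_I\subset M$ be the locus where $I$ is the first set with $dy_I\ne0$. On $M_I$ we have $|\omega^\delta/\delta!|=q^{-\gamma}|dy_I|$, where $\gamma$ is the valuation of a Pfaffian and is therefore definable.

The geometric orbit of $X$ is cut out by invariant polynomials of bounded degree. As in Lemma 1, the fibres of $y_I:M_I\to F^{2\delta}$ thus have at most $b$ points, with $b$ depending only on the family. For $j\le b$, let $R_{I,j}\subset F^{2\delta}$ be the set where the fibre has at least $j$ points. Let $\gamma_{I,j}$ be the $j$-th smallest value of $\gamma$ on the fibre, counted with multiplicity. These sets and functions are definable, and
$$v_X(n)=\sum_{I,j}\int_{R_{I,j}}q^{-\gamma_{I,j}(y)}\,dy.$$
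So $v_X(n)$ is motivic in $(z,e,X,n)$.

Let $\tau$ be the shift $(\tau v)(n)=v(n+1)$. By part (a), for all large $n$,
$$\Gamma_{\mathcal O}(X)=\Big(\prod_{i=1}^{\delta}\frac{1-q^{-2i}\tau}{1-q^{-2i}}\Big)v_X(n).$$
The constants $(1-q^{-2i})^{-1}$ are motivic by definition, so the right side is motivic. Its limit as $n\to\infty$ is the required function. ∎

## 5. Proof of Theorem B(a)

In §§5–6, $p$ is large in terms of $\Phi$. Constants $C$, and the word "bounded", refer to bounds depending only on $\Phi$.

### 5.1. Reduction to semisimple groups

The abelian group $Q=G(F)/Z(G)(F)G_{\rm der}(F)$ embeds in $H^1(F,Z(G_{\rm der}))$, so it has bounded order. Let $Q_X$ be the stabilizer in $Q$ of $G_{\rm der}(F)X$. Let $\mathcal O'\subset\mathcal O$ be a $G_{\rm der}(F)$-orbit, and let $\Gamma'$ denote the germs for $G_{\rm der}$. Summing (1) over $Q$ gives
$$\Gamma_{\mathcal O}(X)=|Q_X|^{-1}\sum_{g\in Q}\Gamma'_{g\mathcal O'}(X).$$
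Both parts of Theorem B for $G$ therefore follow from those for $G_{\rm der}$. From now on $G$ is semisimple. By (2) we may take $n=0$.

### 5.2. Results used

Let $\mathsf G_x$ be the connected reductive quotient at a point $x$ of the building, and put $\mathsf g_x=\mathfrak g_{x,0}/\mathfrak g_{x,0+}$. We view a function on $\mathsf g_x$ as a function on $\mathfrak g$ supported in $\mathfrak g_{x,0}$. The following facts hold for large $p$.

**(F1) Moy–Prasad theory** (see [Ad], [AR]).

- All tori are tame. The filtrations are compatible with tame base change and with twisted Levi subgroups.
- $\mathfrak g_{x,0+}=\{Y:B(Y,\mathfrak g_{x,0})\subset\mathfrak p\}$.
- For $t>0$ there is an isomorphism $G_{x,t}/G_{x,t+}\cong\mathfrak g_{x,t}/\mathfrak g_{x,t+}$, $g\mapsto\xi$, such that $gY\equiv Y+[\xi,Y]\pmod{\mathfrak g_{x,t+}}$ for $Y\in\mathfrak g_{x,0}$.
- A regular semisimple $X$ lies in some $\mathfrak g_{x,0}$ if and only if $\rho(X)\le1$, and in some $\mathfrak g_{x,0+}$ if and only if $\rho(X)<1$.

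**(F2) Nilpotent orbits** [D1, §4.3 and Theorem 5.6.1]. Every nilpotent element of $\mathsf g_x$ lifts to the first member of an $\mathfrak{sl}_2$-triple in $\mathfrak g_{x,0}$. Every nilpotent orbit of $\mathfrak g$ contains such a lift, for some $x$. The number of nilpotent orbits is bounded.

**(F3) Homogeneity** [D2, Theorem 2.1.5]. If $X\in\bigcup_x\mathfrak g_{x,r+}$, then (1) holds for all $\varphi\in\sum_xC_c(\mathfrak g/\mathfrak g_{x,r+})$. (The coefficients supplied by that theorem are the canonical germs, as one sees by dilating test functions.) Taking $r$ slightly negative shows that (1) holds when $\rho(X)\le1$ and $\varphi\in\sum_xC_c(\mathfrak g/\mathfrak g_{x,0})$.

**(F4) Deligne–Lusztig restriction** [Le, Chapter 3 and §6.2], [Bo]. Let $\mathsf L$ be a twisted Levi subgroup of $\mathsf G=\mathsf G_x$. Deligne–Lusztig restriction ${}^*R$ maps invariant functions on $\mathsf g$ to invariant functions on $\mathsf l$, and has these properties.

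1. The value ${}^*R\Theta(Y)$ depends only on the values of $\Theta$ at elements with the same semisimple part as $Y$. It equals $\Theta(Y)$ if that semisimple part has centralizer $\mathsf L$.
2. It commutes with the Fourier transform up to a nonzero scalar.
3. Together with its adjoint $R$, it satisfies the Mackey formula. Adjoints are taken for the inner products $|\mathsf G(k)|^{-1}\sum\Theta\overline{\Theta'}$ and $|\mathsf L(k)|^{-1}\sum\Theta\overline{\Theta'}$.

The Mackey formula writes ${}^*RR$ as a sum of at most $|W|$ composites of a restriction, a conjugation and an induction within $\mathsf L$. By induction on the semisimple rank, ${}^*R$ has bounded operator norm.

### 5.3. The mass of a Moy–Prasad coset

**Lemma 3.** *Let $H,\mathbf\Omega,A$ be as in §2, and let $y$ be a point of the building of $H$ over $F$. Let $\Sigma$ be the set of points of $\mathfrak h_{y,0+}$ at which $\mathbf\Omega$ meets $A$ transversally. If $\dim\Sigma=2m$, then*
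$$\int_\Sigma|\omega^m/m!|\le C_0q^{-m}.$$

*Proof.* Choose $r>0$ with $\mathfrak h_{y,0+}=\mathfrak h_{y,r}$, and use the boxes of §2 for $(y,r)$. Consider a tangent vector at $(u,a)$ with integral coordinates. It is a pair $(\xi,\dot a)$ with $\xi=u^{-1}\dot u\in\mathfrak h_{E,y,0}$ and $\dot a\in\mathfrak h_{E,y,r}$. Its image under $d\pi$ is $u([\xi,a]+\dot a)$.

We can write $\dot a=[\eta,a]$ with $\eta\in\operatorname{Lie}P'$. In both cases of §2, $B(a,[\operatorname{Lie}P',\operatorname{Lie}P'])=0$. Therefore
$$\pi^*\omega\big((\xi,\dot a),(\xi',\dot a')\big)=B(a,[\xi,\xi'])+B(\xi,\dot a')-B(\xi',\dot a).$$
This has absolute value at most $q^{-r}<1$.

On the lattice $L=T_zM\cap\mathfrak o^K$ the form takes values in $F$, hence in $\mathfrak p$. On a basis of $L$ we thus have $|\omega^m/m!|\le q^{-m}$. On the same basis $\max_I|dy_I|=1$, because $L$ is a direct summand of $\mathfrak o^K$. Now apply (3). ∎

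Put
$$J_\Omega=q^{d(\Omega)}\mu_\Omega,\qquad c_{\mathcal O}(X)=q^{\delta(\mathcal O)}\Gamma_{\mathcal O}(X).$$
Then (1) reads $J_X(\varphi)=\sum c_{\mathcal O}(X)J_{\mathcal O}(\varphi)$. We must show that $c_{\mathcal O}(X)$ is bounded for $\rho(X)\le1$. Below, $\Omega$ is always regular semisimple or nilpotent.

**Proposition 4.** *Let $Y_0\in\mathfrak g_{x,0}$, and let $2\bar d$ be the dimension of the $\mathsf G_x$-orbit of its reduction. Then*
$$J_\Omega(Y_0+\mathfrak g_{x,0+})\le|W|C_0\,q^{-\bar d}.$$
*Suppose that $Y_0=e\in\mathcal O$ is the first member of a triple in $\mathfrak g_{x,0}$. Then $J_{\mathcal O}(e+\mathfrak g_{x,0+})=q^{-\bar d}$, and $J_{\mathcal O'}(e+\mathfrak g_{x,0+})=0$ for every nilpotent $\mathcal O'\ne\mathcal O$ with $d(\mathcal O')\le d(\mathcal O)$.*

*Proof.* **Step 1: a good representative.** Let $\bar s+\bar e$ be the Jordan decomposition of the reduction of $Y_0$. Choose a maximal $k$-torus of $\mathsf G_x$ whose Lie algebra contains $\bar s$. Lift it to an $\mathfrak o$-torus $\mathcal T$ in the parahoric group scheme.

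Let $\mathcal T'\subset\mathcal T$ be the largest subtorus killed by all weights $\alpha$ of $\mathcal T$ in $\mathfrak g$ with $d\alpha(\bar s)=0$. Since $p$ is large, $\bar s\in\operatorname{Lie}\mathcal T'(k)$. Lift it to $s\in\operatorname{Lie}\mathcal T'(\mathfrak o)$. Then every nonzero eigenvalue of $\operatorname{ad}s$ is a unit.

The group $H=Z_G(\mathcal T')$ is a twisted Levi subgroup with Lie algebra $\mathfrak h=\mathfrak g_s$. Its building contains $x$, and $\mathsf h_x$ is the centralizer of $\bar s$. By (F2) for $H$, lift $\bar e$ to a triple $(e,h,f)$ in $\mathfrak h_{x,0}$. We may assume $Y_0=s+e$.

If $\bar s=0$, then $s=0$ and $H=G$. This is the case whenever the coset contains a nilpotent element. For the second assertion we use the given triple.

**Step 2: a good slice.** Put $\mathfrak s=\mathfrak h_f$, so that $V=\mathfrak s^\perp=\mathfrak h^\perp\oplus[f,\mathfrak h]$. A subscript $t$ on a subspace denotes its intersection with $\mathfrak g_{x,t}$.

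The operator $\operatorname{ad}s$ on $\mathfrak g$, and the operators $\operatorname{ad}e\operatorname{ad}f$ and $\operatorname{ad}f\operatorname{ad}e$ on $\mathfrak h$, preserve the filtration. They are semisimple and their nonzero eigenvalues are units. So the projections onto their kernels also preserve the filtration. Moreover $\operatorname{ad}Y_0$ has unit determinant on $\mathfrak h^\perp$. It follows that, for all $t$,
$$\mathfrak g_{x,t}=[V_t,Y_0]\oplus\mathfrak s_t=V_t\oplus(\mathfrak h_e)_t.\tag{5}$$
In particular $\dim_kV_0/V_{0+}=2\bar d$.

Let $\Sigma=Y_0+\mathfrak s_{0+}$. For $Y\in\Sigma$, the operators $\operatorname{ad}Y$ and $\operatorname{ad}Y_0$ agree on the associated graded space. So the first equality in (5) also holds with $Y$ in place of $Y_0$. Together with (F1), this gives
$$V_{0+}=\{v\in V:\beta_Y(v,V_0)\subset\mathfrak p\}.$$
For the Liouville measure of $\beta_Y$ we therefore have $\operatorname{vol}(V_0)\operatorname{vol}(V_{0+})=q^{-\dim V}$. Hence $\operatorname{vol}(V_{0+})=q^{-\frac12\dim V-\bar d}$, independently of $Y$. So $\Sigma$ is a good slice, and
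$$\kappa(\mathfrak g_{x,0+}/\mathfrak s_{0+})=q^{-\frac12\dim V-\bar d}.$$

**Step 3: equidistribution.** Let $(g,Y)$ be uniformly distributed in $G_{x,0+}\times\Sigma$. We claim that $gY$ is uniformly distributed in $Y_0+\mathfrak g_{x,0+}$.

Fix $t>0$, $g'\in G_{x,t}$ and $Z\in\mathfrak s_t$. Replacing $(g,Y)$ by $(gg',Y+Z)$ preserves its distribution. By (F1), it changes $gY$ by $[\xi,Y_0]+Z$ modulo $\mathfrak g_{x,t+}$, where $\xi$ corresponds to $g'$. By (5), these elements exhaust $\mathfrak g_{x,t}/\mathfrak g_{x,t+}$. The claim follows by induction on the jumps $t$.

Apply Lemma 2 to the indicator function of $G_{x,0+}\times\Sigma$. With $m=d(\Omega)-\frac12\dim V$, we obtain
$$J_\Omega(Y_0+\mathfrak g_{x,0+})=q^{-\bar d}\,q^m\nu_\Omega(\Sigma).\tag{6}$$
The second assertion of the proposition now follows from (4).

**Step 4: the bound.** The set $(\Omega\cap\Sigma)-s$ lies in at most $|W|$ geometric $H$-orbits, each regular semisimple or nilpotent. These orbits meet $e+\mathfrak s$ transversally in $\mathfrak h$ along this set. Translation by $-s$ preserves their symplectic forms, because $B(s,[\mathfrak h,\mathfrak h])=0$.

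The element $\bar e$ lies in the nilradical of a rational Borel subalgebra of $\mathsf h_x$. Thus $e+\mathfrak h_{x,0+}\subset\mathfrak h_{y,0+}$ for some $y$. Lemma 3 gives $\nu_\Omega(\Sigma)\le|W|C_0q^{-m}$. Substitute this in (6). ∎

For a $\mathsf G_x(k)$-invariant function $\Theta$ on $\mathsf g_x$, put
$$\|\Theta\|_2^2=\sum_Y|\Theta(Y)|^2,\qquad\|\Theta\|_*=\max_{\mathsf o}|\mathsf o|^{1/2}|\Theta(\mathsf o)|,$$
where $\mathsf o$ runs over the $\mathsf G_x(k)$-orbits. Clearly $\|\Theta\|_*\le\|\Theta\|_2$.

**Lemma 5.** *We have $|J_\Omega(\Theta)|\le C\|\Theta\|_*$.*

*Proof.* An orbit $\mathsf o$ of dimension $2\bar d$ satisfies
$$C^{-1}q^{2\bar d}\le|\mathsf o|\le Cq^{2\bar d}.\tag{7}$$
Indeed, a connected linear $k$-group of dimension $i$ has between $(q-1)^i$ and $(q+1)^i$ points, and the centralizers have boundedly many components. Proposition 4 therefore gives $J_\Omega(1_{\mathsf o})\le C|\mathsf o|^{1/2}$.

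It remains to show that the reduction of $\Omega\cap\mathfrak g_{x,0}$ meets boundedly many orbits. Let $Y\in\Omega\cap\mathfrak g_{x,0}$ reduce to $\bar s+\bar e$. The eigenvalues of $\bar s$ on the $\mathsf G_x$-module $\bigoplus_{0\le t<1}\mathfrak g_{x,t}/\mathfrak g_{x,t+}$ are the reductions of the eigenvalues of $\operatorname{ad}Y$. So they are determined by $\Omega$.

The weights of this module span the dual of a Cartan subalgebra of $\mathsf g_x$, since $G$ is semisimple and $p$ is large. Hence $\bar s$ lies in boundedly many geometric classes. Each of these gives boundedly many rational orbits of $\bar s+\bar e$. ∎

### 5.4. Test functions of depth zero

**Lemma 6.** *Let $\phi$ be an invariant function on $\mathsf g_x$ with nilpotent support. There is an invariant function $\Theta$ that agrees with $\phi$ on nilpotent elements, has nilpotently supported Fourier transform, and satisfies $\|\Theta\|_*\le C\|\phi\|_2$.*

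*Proof.* Let $\Theta$ be any invariant function with nilpotently supported Fourier transform. Let $\phi$ be its restriction to the nilpotent cone, extended by zero. Let $s+n$ be a Jordan decomposition in $\mathsf g_x$, and let $\mathsf L$ be the centralizer of $s$.

By (F4), the Fourier transform of ${}^*R\Theta$ is supported on nilpotent elements of $\mathsf l$. These are orthogonal to the central element $s$, so ${}^*R\Theta$ is invariant under translation by $s$. Using (F4) again,
$$\Theta(s+n)={}^*R\Theta(s+n)={}^*R\Theta(n)={}^*R\phi(n).$$
If $\mathsf o$ is the orbit of $s+n$, it follows that
$$|\mathsf o|\,|\Theta(\mathsf o)|^2\le\frac{|\mathsf G_x(k)|}{|\mathsf L(k)|}\sum_{\mathsf l}|{}^*R\phi|^2\le\|{}^*R\|^2\|\phi\|_2^2.$$
This is the required estimate. It also shows that $\Theta\mapsto\phi$ is injective. The Fourier transform shows that the source and target of this map have the same dimension, so the map is bijective. ∎

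For each $\mathcal O$, choose $x$ and $e\in\mathcal O$ as in (F2). Let $\mathsf o$ be the orbit of the reduction of $e$, and put
$$\phi_{\mathcal O}=q^{\bar d}|\mathsf o|^{-1}1_{\mathsf o}.$$
By (7), $\|\phi_{\mathcal O}\|_2\le C$. Let $\Theta_{\mathcal O}$ be the extension given by Lemma 6. By Lemma 5, $|J_\Omega(\Theta_{\mathcal O})|\le C$ for all $\Omega$.

The function $\Theta_{\mathcal O}$ is a linear combination of additive characters of $\mathfrak g_{x,0}$ attached to nilpotent elements $n\in\mathsf g_x$. Such a character is trivial on the Iwahori subalgebra lifting a rational Borel subalgebra that contains $n$. Hence $\Theta_{\mathcal O}\in\sum_yC_c(\mathfrak g/\mathfrak g_{y,0})$.

The functions $\Theta_{\mathcal O}$ and $\phi_{\mathcal O}$ have the same nilpotent orbital integrals. So for $\rho(X)\le1$, (F3) and Proposition 4 give
$$J_X(\Theta_{\mathcal O})=c_{\mathcal O}(X)+\sum_{d(\mathcal O')>d(\mathcal O)}c_{\mathcal O'}(X)\,J_{\mathcal O'}(\Theta_{\mathcal O}).$$
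The sum has boundedly many terms. Descending induction on $d(\mathcal O)$ shows that $|c_{\mathcal O}(X)|\le C$. This proves Theorem B(a). ∎

## 6. Proof of Theorem B(b)

Assume $\operatorname{char}F=0$. Let $\mathcal V$ be the span of all nilpotently supported invariant functions on all the $\mathsf g_x$. For $\phi\in\mathcal V$ put
$$|\phi|_{\rm rs}=\sup_{X\in\mathfrak g^{\rm rs}}|J_X(\phi)|,\qquad|\phi|_{\rm all}=\sup_\Omega|J_\Omega(\phi)|.$$
Note that $J_X(\phi)=0$ unless $\rho(X)<1$.

**Proposition 7.** *For $\phi\in\mathcal V$ we have $|\phi|_{\rm all}\le C|\phi|_{\rm rs}$.*

This implies Theorem B(b). By Proposition 4, the matrix $J_{\mathcal O'}(\phi_{\mathcal O})$ is unitriangular, so some $\phi\in\mathcal V$ has $J_{\mathcal O}(\phi)=a_{\mathcal O}$ for all $\mathcal O$. By (F3) with $r=0$, we have $J_X(\phi)=\sum a_{\mathcal O}c_{\mathcal O}(X)$ for $\rho(X)<1$.

We prove the proposition in four steps. Below, groups stand for their $F$-points.

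Give $\mathfrak g$ and its Levi and Cartan subalgebras the measures that are self-dual for $B$ and an additive character of conductor $\mathfrak p$. Give the groups the corresponding measures. Then
$$J_X(\varphi)=|D(X)|^{1/2}\int_{G/T}\varphi(gX)\,dg.$$
Define $J^M_X$ in the same way for a Levi subgroup $M$. By self-duality,
$$\operatorname{vol}(M_{z,0})\operatorname{vol}(\mathfrak m_{z,0+})=|\mathsf M_z(k)|\,q^{-\dim\mathsf M_z}\in[C^{-1},C],\tag{8}$$
and likewise for maximal tori. On the split centre $A_M$, give the maximal compact subgroup volume $1$.

### Step 1: cuspidal functions

Call an invariant function $\phi$ on $\mathsf g_y$ *cuspidal* if $\sum_{u\in\mathsf u}\phi(Z+u)=0$ for every proper rational parabolic subalgebra $\mathsf l\oplus\mathsf u$ and every $Z\in\mathsf l$. Let $\mathcal C_y$ be the space of cuspidal functions with nilpotent support.

By adjunction and induction on the rank, every nilpotently supported invariant function on $\mathsf g_x$ is a sum of Harish-Chandra inductions of such functions on Levi subalgebras. Viewed on $\mathfrak g$, an induction from a parabolic $\mathsf P$ is a sum of $|(\mathsf G_x/\mathsf P)(k)|$ conjugates of an element of $\mathcal C_y$, where $y$ lies in the facet corresponding to $\mathsf P$.

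Fix an apartment $\mathcal A$, with split torus $A_0$. Modulo functions with vanishing orbital integrals, we thus have $\mathcal V=\sum_{y\in\mathcal A}\mathcal C_y$.

For $y\in\mathcal A$, let $M_y\supset A_0$ be the Levi subgroup whose split centre has cocharacters spanning the direction of the facet of $y$. If $M_y=M$, the image $z$ of $y$ in the reduced building of $M$ is a vertex, and $\mathsf g_y=\mathsf m_z$.

Conversely, let $z$ be such a vertex. A cuspidal nilpotently supported function $\phi$ on $\mathsf m_z$ defines an element $\phi^G\in\mathcal C_y$ for each generic $y$ above $z$. *The orbital integrals of $\phi^G$ do not depend on $y$.* To see this, join two choices by a segment. At a non-generic point $x$ of the segment, the two sides determine opposite parabolics of $\mathsf G_x$ with Levi factor $\mathsf M_z$. These have the same index, and Harish-Chandra induction is independent of the parabolic by the Mackey formula.

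### Step 2: parabolic descent

Let $P=MU$ be a parabolic subgroup with $M\supset A_0$. Let $y\in\mathcal A$, $\phi\in\mathcal C_y$ and $X\in\mathfrak m\cap\mathfrak g^{\rm rs}$. We claim that
$$J_X(\phi)=\sum_{w:\ M_{wy}\subset M}J_X^M\big((w\phi)|_{\mathfrak m}\big),\tag{9}$$
where $w$ runs over representatives in $N_G(A_0)$ for $P\backslash G/G_{y,0}$.

Split the integral over $G/T$ into double cosets. After translation, the term for $w$ is the integral of $w\phi$ over $G_{y',0}P/T$, where $y'=wy$.

For $Z$ in the $M$-orbit of $X$, the bijection $U\to\mathfrak u$, $u\mapsto uZ-Z$, has Jacobian $|D(X)/D^M(X)|^{1/2}$. So the term is a multiple of $J^M_X$ applied to
$$Z\mapsto\int_{\mathfrak u}(w\phi)(Z+u)\,du.$$
By cuspidality this function vanishes unless $\mathfrak u_{y',0}=\mathfrak u_{y',0+}$, which means $M_{y'}\subset M$.

In that case $G_{y',0}P=U^-_{y',0}P$, and the term equals
$$\operatorname{vol}(\mathfrak u^-_{y',0}\oplus\mathfrak u_{y',0})\,J^M_X\big((w\phi)|_{\mathfrak m}\big).$$
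This lattice is self-dual, so its volume is $1$. This proves (9).

Applying (9) inside $M$ shows that cuspidal functions at vertices of the reduced building of $M$ have vanishing orbital integrals at non-elliptic regular elements of $\mathfrak m$.

### Step 3: an orthogonality formula

Let $z,z'$ be vertices of the reduced building of $M$, and let $n\ge0$. Let $\varphi\in C_c^\infty(\mathfrak m)$ be supported in $\mathfrak m_{z,-n}$ and invariant under translation by $\mathfrak m_{z,n+}$. Let $\psi'$ be cuspidal at $z'$. In a common apartment, choose simple roots making $z'-z$ dominant. Then
$$\alpha(z'-z)>n\ \text{ for some simple root }\alpha\quad\Longrightarrow\quad\int_{\mathfrak m}\varphi\,\overline{\psi'}=0.\tag{10}$$

Indeed, the maximal parabolic $LU$ defined by $\alpha$ satisfies $\mathfrak u_{z,-n}\subset\mathfrak u_{z',0+}$ and $\mathfrak u^-_{z',0}\subset\mathfrak m_{z,n+}$. So the support of $\varphi\overline{\psi'}$ reduces at $z'$ into the proper parabolic subalgebra $\mathsf l\oplus\mathsf u^-$, and $\varphi$ is invariant under $\mathfrak u^-_{z',0}$. Integrating first over cosets of $\mathfrak u^-_{z',0}$ gives zero.

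Taking $n=0$, we see that cuspidal functions at distinct vertices are orthogonal.

Now let $\psi$ be a finite sum of nilpotently supported cuspidal functions at vertices, and define
$$\Lambda(\varphi)=\int_{M/A_M}\int_{\mathfrak m}\varphi(Z)\overline{\psi(gZ)}\,dZ\,dg.$$
By (10) the inner integral has compact support in $g$. So $\Lambda$ is an invariant distribution. Its Fourier transform is supported in the closure of $M\cdot\operatorname{supp}\hat\psi$.

Harish-Chandra proved that the Fourier transform of an invariant distribution supported in the closure of the conjugates of a compact set is a locally integrable function [HC, Theorem 4.4]. Thus $\Lambda$ is a locally integrable invariant function. On the elliptic regular set the action of $M/A_M$ is proper, so there this function is $X\mapsto\int_{M/A_M}\overline{\psi(gX)}\,dg$.

The non-elliptic orbital integrals of $\psi$ vanish by Step 2. The Weyl integration formula therefore gives
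$$\Lambda(\psi)=\sum_{T}\frac{\operatorname{vol}(T/A_M)}{|N_M(T)/T|}\int_{\mathfrak t}|J^M_X(\psi)|^2\,dX,\tag{11}$$
where $T$ runs over the conjugacy classes of elliptic maximal tori of $M$.

These tori are tame, so there are boundedly many classes. Let $T_0$ be the parahoric subgroup of $T$. By the Kottwitz homomorphism, $[T:T_0A_M]$ depends only on the actions of inertia and Frobenius on $X_*(T)$, so it is bounded. With (8) this gives
$$\operatorname{vol}(T/A_M)\operatorname{vol}(\mathfrak t_{0+})\le C.\tag{12}$$

### Step 4: induction

Let $\mathcal V_j$ be the sum of the spaces $\mathcal C_y$ with $y\in\mathcal A$ and $\dim A_{M_y}\le j$. We prove Proposition 7 on $\mathcal V_j$ by induction on $j$, starting from $\mathcal V_{-1}=0$.

By Step 1, without changing orbital integrals, we can write $\phi\in\mathcal V_j$ as
$$\phi=\phi'+\sum_M\sum_z\phi_{M,z}^G,\qquad\phi'\in\mathcal V_{j-1}.$$
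Here $M$ runs over representatives of the conjugacy classes of Levi subgroups with $\dim A_M=j$. For each $M$, $z$ runs over representatives of the $N_G(M)$-orbits of vertices in its reduced building. There are boundedly many pairs $(M,z)$. After averaging, we may assume that $\phi_{M,z}$ is invariant under the stabilizer of $z$ in $N_G(M)$.

Fix $M$ and apply (9). The condition $M_{wy}\subset M$ excludes $\phi'$ and all terms belonging to the other Levi subgroups. So for $X\in\mathfrak m\cap\mathfrak g^{\rm rs}$,
$$J_X(\phi)=J^M_X(\psi),\qquad\psi=\sum_z\sum_w w\phi_{M,z}.$$
For each $z$, the inner sum is over a finite subset of $N_G(M)$ containing $1$. Since $J_X(\phi)$ vanishes for $X\in\mathfrak t\setminus\mathfrak t_{0+}$, equations (11) and (12) give
$$\Lambda(\psi)\le C|\phi|_{\rm rs}^2.$$

Next expand $\Lambda(\psi)$ from its definition. For $g\in M$, the inner product of $w\phi_{M,z}$ and $gw'\phi_{M,z'}$ vanishes unless $wz=gw'z'$. In that case $z=z'$, and the two functions are equal by invariance under the stabilizer. So every term is nonnegative.

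Keeping only the terms with $z=z'$, $w=w'=1$ and $g\in M_{z,0}A_M$, and using (8), we get
$$\Lambda(\psi)\ge C^{-1}\sum_z\|\phi_{M,z}\|_2^2.$$
Hence $\|\phi_{M,z}\|_2\le C|\phi|_{\rm rs}$. By Lemma 5, $|\phi^G_{M,z}|_{\rm all}\le C|\phi|_{\rm rs}$.

It follows that $|\phi'|_{\rm rs}\le C|\phi|_{\rm rs}$. The induction hypothesis gives $|\phi'|_{\rm all}\le C|\phi|_{\rm rs}$. Adding these bounds proves Proposition 7, and with it Theorem B(b). ∎

## 7. Proof of the Corollary

By (2) we may take $n=0$, and by Theorem B(a) we may assume $p<p_0$. Take one of the finitely many definable families covering the given root datum. Restrict $\mathbf\Gamma$ to the definable set where $\rho(X)\le1$.

Over a fixed $p$-adic field there are finitely many groups with this root datum, up to isomorphism. Each has finitely many nilpotent orbits and finitely many classes of Cartan subalgebras. The set $\{\rho\le1\}$ is compact in each Cartan subalgebra, and normalized germs are locally bounded there by Harish-Chandra's theorem [K2, Theorem 17.9]. Our normalization is intrinsic, so the restriction of $\mathbf\Gamma_F$ is bounded for each $p$-adic field $F$.

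By [CGH, Theorem 2.1.1] and the remark accompanying it, every motivic function admits integers $a\ge0$ and $c_1\ge1$ with the following property: for each $F$ on which it is bounded, it is bounded by $q^a|c_1|^{-1}$.

For $p<p_0$ we have $q\le|p_0!|^{-1}$. So the Corollary holds with $c=c_1(p_0!)^{a+N}$ for this family. Taking the product of these integers over the finitely many families finishes the proof. ∎
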